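\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}

\title{Optimal Sobolev Regularity for Two-Operator Bellman Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal interior Sobolev regularity for Bellman equations with two operators. Let $L_1,L_2$ be uniformly elliptic operators with smooth coefficients, and let $f_1,f_2$ be smooth. We prove that every solution of
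\[\max\{L_1u-f_1,\,L_2u-f_2\}=0\qquad\text{in }B_1\subset\R^n\]
belongs to $W^{s,p}_{\loc}$ whenever $s<3+\frac1p$ and $s\leq2+\frac4p$. If $n\geq4$, this fails for every other pair $(s,p)$.

In particular, solutions are in $W^{3,4}_{\loc}$ in every dimension and for every ellipticity ratio, and the exponent $4$ is optimal for $n\geq4$. The main tool is an integral substitute for the Alt--Caffarelli--Friedman estimate, valid when the two phases are governed by different operators.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{The third derivatives of a solution}

The simplest nonsmooth, convex, fully nonlinear equation is the Bellman equation with two operators,
\begin{equation}\label{eq:bellman}
\max\{L_1u-f_1,\,L_2u-f_2\}=0\qquad\text{in }B_1\subset\R^n,\quad n\geq2.
\end{equation}
Here, for some $0<\lambda\leq\Lambda$,
\begin{equation}\label{eq:operators}
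L_iu=\tr(A_i(x)D^2u)+b_i(x)\cdot\nabla u+c_i(x)u,\qquad \lambda\Id_n\leq A_i\leq\Lambda\Id_n,
\end{equation}
and the symmetric matrices $A_i$, as well as $b_i$, $c_i$, and $f_i$, are smooth in $B_1$. The equation describes the optimal control of a diffusion that can be run in either of two regimes.

Br\'ezis and Evans \cite{BrezisEvans1979} proved that solutions of the Dirichlet problem for \eqref{eq:bellman} satisfy
\[u\in W^{3,2}_{\loc}\cap C^{2,\alpha}_{\loc}\qquad\text{for some }\alpha>0.\]
The H\"older estimate was later extended to all convex equations by Evans and Krylov \cite{Evans1982,Krylov1982}; see also \cite{CaffarelliCabre1995,GilbargTrudinger2001}. Third derivatives may jump where the active operator changes, so the best one can hope for is that they are bounded. Br\'ezis and Evans asked whether they belong to $L^p$ for every finite $p$ \cite[Remark~4.2]{BrezisEvans1979}.

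For constant coefficients in the plane, Caffarelli, De Silva, and Savin proved that $D^3u$ is indeed bounded \cite{CaffarelliDeSilvaSavin2018}. In higher dimensions the answer is negative. Fern\'andez-Real recently showed \cite[Theorem~1.1]{FernandezReal2026} that, for each $\sigma\in(0,1)$, there are constant positive definite matrices $A_1,A_2$ and a nonzero $u_\sigma\in C^{2,\sigma}_{\loc}(\R^4)$ with
\begin{equation}\label{eq:example}
\max_{i=1,2}\tr(A_iD^2u_\sigma)=0,\qquad u_\sigma(tx)=t^{2+\sigma}u_\sigma(x)\quad\text{for }t>0.
\end{equation}
Thus, for $n\geq4$, the H\"older exponent of the Hessian cannot be chosen independently of the ellipticity ratio, and $W^{3,p}$ regularity fails in general for each $p>4$.

This raises the question of what regularity all two-operator equations do share. Between the theorem of Br\'ezis and Evans and the examples \eqref{eq:example} lies the whole range $2<p\leq4$. To our knowledge, in dimensions $n\geq3$ no $W^{3,p}$ estimate was available with an exponent $p>2$ independent of the ellipticity. We show that the threshold is exactly $p=4$, and we answer the same question in the full scale of Sobolev spaces.

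\subsection{Main results}

We work with classical solutions, which is no restriction in view of the Evans--Krylov theorem. For noninteger $s$, $W^{s,p}$ denotes the Sobolev--Slobodeckij space.

\begin{thm}\label{thm:main}
Let $s>0$ and $1\leq p<\infty$ satisfy
\begin{equation}\label{eq:range}
s<3+\frac1p\qquad\text{and}\qquad s\leq2+\frac4p.
\end{equation}
Then every solution $u\in C^2(B_1)$ of \eqref{eq:bellman}--\eqref{eq:operators} belongs to $W^{s,p}_{\loc}(B_1)$. Moreover,
\[u\in W^{3,4+\eps}_{\loc}(B_1)\qquad\text{for some }\eps=\eps(n,\lambda,\Lambda)>0.\]

Conversely, if $n\geq4$ and \eqref{eq:range} fails, then there is an equation \eqref{eq:bellman}, with constant coefficients and $f_1=f_2=0$, having a solution that is not in $W^{s,p}_{\loc}(B_1)$.
\end{thm}

The new content is the positive statement. The converse follows from a piecewise cubic solution and from \eqref{eq:example}. Hence, as far as Sobolev spaces can detect, these two are the worst singularities in every dimension $n\geq4$.

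For $p=2$, Theorem~\ref{thm:main} improves the $H^3$ regularity of \cite{BrezisEvans1979} to $H^s$ for all $s<7/2$. The two conditions in \eqref{eq:range} meet at $(s,p)=(10/3,3)$. For $p\leq3$, the third derivatives of any solution have the Sobolev regularity of a step function, and this is optimal in every dimension $n\geq2$.

As a consequence, singularities like those in \eqref{eq:example} can occur only on small sets. For $\beta\in(0,1)$, let
\[\Sigma_\beta(u):=\Bigl\{x\in B_1:\ \limsup_{r\downarrow0}\,r^{-\beta}\osc_{B_r(x)}D^2u=\infty\Bigr\}.\]

\begin{cor}\label{cor:dimension}
Let $u\in C^2(B_1)$ solve \eqref{eq:bellman}--\eqref{eq:operators}. Then
\[\dim_{\mathcal H}\Sigma_\beta(u)\leq n-4+3\beta,\]
with the understanding that $\Sigma_\beta(u)$ is empty if the right-hand side is negative.
\end{cor}

Adding dummy variables to $u_\sigma$, with $\sigma<\beta$, gives a solution for which $\Sigma_\beta$ has dimension at least $n-4$. The bound is therefore sharp in the limit $\beta\downarrow0$. We do not settle whether solutions are $C^{2,1}$ in dimension three, and for $n=3$ we make no claim of optimality when $p>3$.

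\medskip

Our second result is the inequality behind Theorem~\ref{thm:main}. It concerns arbitrary pairs of segregated subsolutions, with no condition along the interface.

\begin{thm}\label{thm:two-phase}
Let $A_1,A_2$ be constant symmetric matrices with $\lambda\Id_n\leq A_i\leq\Lambda\Id_n$. Let $g_1,g_2\in C(B_1)$ be bounded and satisfy, in the sense of distributions,
\[g_i\geq0,\qquad \tr(A_iD^2g_i)\geq0,\qquad g_1g_2=0\qquad\text{in }B_1.\]
Then, for every $0<r\leq1/4$,
\begin{equation}\label{eq:two-phase}
\int_{B_{1/2}}\Bigl(\sup_{B_r(x)}g_1\Bigr)\Bigl(\sup_{B_r(x)}g_2\Bigr)^2dx\leq Cr^4\,\|g_1\|_{L^\infty(B_1)}\|g_2\|_{L^\infty(B_1)}^2,
\end{equation}
where $C=C(n,\lambda,\Lambda)$.
\end{thm}

Only the constant in \eqref{eq:two-phase} depends on the dimension and on the matrices. The power $r^4$ does not, and it is attained by the pair $g_1=x_1^+$, $g_2=x_1^-$.

\subsection{The two-phase viewpoint}

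When $A_1=A_2$, the monotonicity formula of Alt, Caffarelli, and Friedman \cite{AltCaffarelliFriedman1984} gives the pointwise bound
\[\sup_{B_r(x)}g_1\cdot\sup_{B_r(x)}g_2\leq Cr^2\,\|g_1\|_{L^\infty(B_1)}\|g_2\|_{L^\infty(B_1)}.\]
For different matrices, Soave and Terracini \cite{SoaveTerracini2023} proved a monotonicity formula with a smaller exponent, which depends on the matrices, and showed that some loss is unavoidable. The profiles in \cite{FernandezReal2026} show that for $n\geq4$ no fixed positive power of $r$ survives pointwise. Theorem~\ref{thm:two-phase} says that the behavior of a flat interface does survive on average.

The natural setting for this inequality is the broken-conductivity equation
\[\diver\bigl(A_1\nabla q^+-A_2\nabla q^-\bigr)=0,\]
which is satisfied by $q=(L_1-L_2)u$ when $L_i=\tr(A_iD^2)$ with constant $A_i$, and $f_i=0$. This link between the two problems was used by Andersson and Mikayelyan \cite{AnderssonMikayelyan2013}, who proved partial regularity of the nodal set, and in \cite{CaffarelliDeSilvaSavin2018,FernandezReal2026}. We show that every continuous solution $q$ has its gradient in $L^4_{\loc}$, together with an endpoint estimate for $p=3$; see Corollary~\ref{cor:broken}.

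\subsection{Ideas of the proofs}

Consider first constant coefficients and $f_i=0$. The functions $g_1=-L_2u$ and $g_2=-L_1u$ are nonnegative, their product vanishes, and
\[-L_1L_2u=L_1g_1=L_2g_2.\]
At a given point and scale we may use either expression on the right. Hence $L_1L_2u$ is controlled by the \emph{smaller} of the local averages of $g_1$ and $g_2$. Theorem~\ref{thm:two-phase} bounds this minimum in $L^3$ by $r^{4/3}$. Since $L_1L_2$ is elliptic of order four, $u$ then has $2+\frac43$ derivatives in $L^3$, in the Besov sense. The other exponents follow by interpolation, and variable coefficients are reached by freezing them at every scale.

Theorem~\ref{thm:two-phase} is inspired by a result of Lawler \cite{Lawler1989,Lawler1991}. In dimension $n\leq3$, the probability that one random walk avoids two others up to distance $1/r$ is comparable to $r^{4-n}$. His argument joins the two walks into a single two-sided path, and relies on translation invariance rather than on rotational symmetry. This is the origin of the powers $1$, $2$, and $4$ in \eqref{eq:two-phase}.

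Our proof does not use Lawler's theorem, and runs as follows. For any finite set $S$, the function $\max_{y\in S}g_1(\,\cdot+y)$ is again a subsolution, and its Riesz mass is bounded independently of $S$. It also vanishes wherever the translate of $S$ fits inside $\{g_2>0\}$. We take for $S$ the range of a random walk adapted to $A_2$. The average over $S$ is a Dirichlet energy, and this produces the square of $g_2$.

Section~\ref{sec:two-phase} proves Theorem~\ref{thm:two-phase}. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:dimension}.

\section{Proof of Theorem~\ref{thm:two-phase}}\label{sec:two-phase}

\subsection{Averages over ellipsoids}

Dividing the equations by $\lambda$, we assume throughout the paper that
\[\Id_n\leq A_i\leq K^2\Id_n,\qquad K:=\sqrt{\Lambda/\lambda}.\]
A constant is \emph{universal} if it depends only on $n$ and $K$. In this section $L_i=\tr(A_iD^2)$ has constant coefficients, and $C$ and $c$ denote positive universal constants.

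Let $E_i:=A_i^{1/2}B_1$, so that $B_1\subset E_i\subset B_K$. Given a radius $\rho>0$, define
\[P_ig(x):=\fint_{x+\rho E_i}g.\]
Each $P_i$ is the convolution with an even probability density. If $g$ is continuous and $L_ig\geq0$, then $y\mapsto g(x+A_i^{1/2}y)$ is subharmonic, and so $g\leq P_ig$. Adding $|y|^2/(2n)$ to this function, we also see that
\begin{equation}\label{eq:mean-value}
L_ig\geq-1\ \text{ in }\R^n\qquad\Longrightarrow\qquad g\leq P_ig+\rho^2\ \text{ in }\R^n.
\end{equation}

We will use the following iteration several times.

\begin{lem}\label{lem:iteration}
Let $\tau\in(0,1)$, $\kappa>0$, and $M\geq0$. Let $\Phi:(0,r_0]\to[0,\infty)$ be bounded and satisfy
\[\Phi(\tau r)\leq\tfrac12\tau^\kappa\Phi(r)+Mr^\kappa\qquad\text{for all }0<r\leq r_0.\]
Then $\Phi(r)\leq\tau^{-\kappa}\bigl(2M+r_0^{-\kappa}\sup\Phi\bigr)r^\kappa$ for all $0<r\leq r_0$.
\end{lem}

\begin{proof}
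The bound is immediate for $r\in(\tau r_0,r_0]$. If it holds at $r$, then by assumption it holds at $\tau r$.
\end{proof}

\subsection{A random walk estimate}

The core of the proof is the following estimate at a single scale.

\begin{prop}\label{prop:walk}
Let $0<\rho\leq1$, and let $g_1,g_2\in C_c(B_1)$ be nonnegative, with
\[g_1g_2=0,\qquad g_i\leq P_ig_i+\rho^2\qquad\text{in }\R^n.\]
Then
\[\int_{\R^n}(P_1g_1)\;g_2^2\;P_2\one_{\{g_2=0\}}\,dx\leq C\rho^4.\]
\end{prop}

\begin{proof}
Write
\[D:=\{g_2>0\},\qquad w:=P_1g_1,\qquad \chi:=P_2\one_{\R^n\setminus D}.\]

\emph{Step 1: Maxima of translates.}
We claim that, for every nonempty finite set $S\subset B_2$,
\begin{equation}\label{eq:shape}
\int_{\{x\,:\,x+S\subset D\}}\ \max_{x+S}w\ dx\leq|B_3|\,\rho^2.
\end{equation}
Indeed, let $\phi(x):=\max_{y\in S}g_1(x+y)$, which vanishes outside $B_3$. Since $P_1$ preserves order and commutes with translations,
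\[P_1\phi(x)\geq\max_{x+S}w\geq\phi(x)-\rho^2.\]
As $\int P_1\phi=\int\phi$, it follows that
\[\int_{\{\phi=0\}}\max_{x+S}w\ dx\leq\int_{\{\phi=0\}}P_1\phi=\int_{\{\phi>0\}}(\phi-P_1\phi)\leq|B_3|\,\rho^2.\]
If $x+S\subset D$, then $\phi(x)=0$, because $g_1=0$ in $D$. This proves \eqref{eq:shape}.

\smallskip

\emph{Step 2: Exit times.}
Let $(Y_j)_{j\geq0}$ be the random walk with $Y_0=0$ and independent steps uniformly distributed in $\rho E_2$. Let $S_j:=\{Y_0,\dots,Y_j\}$. For a Borel set $U\subset B_2$, the function
\[T_U(x):=\sum_{j=0}^\infty\PP(x+S_j\subset U)\]
is the expected exit time from $U$ of the walk $x+Y_j$. It vanishes outside $U$.

The process $|Y_j|^2-j\,\EE|Y_1|^2$ is a martingale, and $\EE|Y_1|^2\geq\rho^2/3$. Up to and including the exit time we have $|Y_j|\leq4+K$. Optional stopping therefore gives
\begin{equation}\label{eq:exit-upper}
T_U\leq C\rho^{-2}.
\end{equation}
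Conditioning on the first step gives
\begin{equation}\label{eq:exit-equation}
T_U-P_2T_U=1\qquad\text{in }U.
\end{equation}

By assumption, $g_2\leq\one_D(\rho^2+P_2g_2)$. Iterating this inequality, we obtain for every $J\geq0$
\[g_2(x)\leq\rho^2\sum_{j=0}^{J}\PP(x+S_j\subset D)+\|g_2\|_{L^\infty}\,\PP(x+S_J\subset D).\]
The last term tends to zero as $J\to\infty$, by \eqref{eq:exit-upper}. Hence
\begin{equation}\label{eq:exit-lower}
g_2\leq\rho^2T_D.
\end{equation}

\smallskip

\emph{Step 3: Averaging over the walk.}
For $t>0$, let $D_t:=D\cap\{w\leq t\}$ and
\[h_t(x):=T_D(x)-T_{D_t}(x)=\sum_{j=0}^\infty\PP\Bigl(x+S_j\subset D,\ \max_{x+S_j}w>t\Bigr).\]
Since $0\in S_j$ and $D\subset B_1$, the inclusion $x+S_j\subset D$ forces $S_j\subset B_2$. Thus Tonelli's theorem, \eqref{eq:shape} with $S=S_j$, and \eqref{eq:exit-upper} yield
\begin{equation}\label{eq:energy-upper}
\begin{aligned}
\int_0^\infty\!\!\int_{\R^n}h_t\,dx\,dt
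&=\sum_{j=0}^\infty\EE\int_{\{x\,:\,x+S_j\subset D\}}\ \max_{x+S_j}w\ dx\\
&\leq|B_3|\,\rho^2\sum_{j=0}^\infty\PP(S_j\subset B_2)
=|B_3|\,\rho^2\,T_{B_2}(0)\leq C.
\end{aligned}
\end{equation}

\smallskip

\emph{Step 4: The Dirichlet energy.}
Consider the symmetric bilinear form
\[\mathcal E(\varphi,\psi):=\int_{\R^n}\varphi\,(\psi-P_2\psi)\,dx\qquad\text{on }L^2(\R^n).\]
By \eqref{eq:exit-equation}, $\mathcal E(\varphi,T_U)=\int\varphi$ whenever $\varphi$ vanishes outside $U$. Consequently,
\begin{align*}
\mathcal E(h_t,h_t)&=\mathcal E(T_D,T_D)-2\mathcal E(T_{D_t},T_D)+\mathcal E(T_{D_t},T_{D_t})\\
&=\int T_D-\int T_{D_t}=\int h_t.
\end{align*}
On the other hand,
\[\mathcal E(h_t,h_t)=\frac12\int_{\R^n}\fint_{x+\rho E_2}\bigl(h_t(x)-h_t(y)\bigr)^2dy\,dx.\]
We keep only the pairs $(x,y)$ with exactly one point in $D$. Since $h_t=0$ outside $D$, and $h_t=T_D$ in $D\setminus D_t$, this gives
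\[\int h_t\geq\int_Dh_t^2\,\chi\geq\int_{D\cap\{w>t\}}T_D^2\,\chi.\]
Integrating in $t$ and using \eqref{eq:energy-upper}, we find $\int_Dw\,T_D^2\,\chi\leq C$. The result now follows from \eqref{eq:exit-lower}.
\end{proof}

\subsection{Proof of the two-phase inequality}

It remains to remove the factor $P_2\one_{\{g_2=0\}}$. This factor is small only where the first phase has small density. At such points $g_1$ is much larger at the next scale, so their contribution can be absorbed. From now on we write
\[\omega_i(x,r):=\sup_{B_r(x)}g_i.\]

\begin{proof}[Proof of Theorem~\ref{thm:two-phase}]
We may assume that $0\leq g_i\leq1$. Fix a smooth function $0\leq\psi\leq1$ with $\psi=0$ in $B_{3/4}$ and $\psi=1$ outside $B_{7/8}$. Choose a universal $N\geq1$ with $|L_i\psi|\leq N$, and let
\[\bar g_i:=N^{-1}(g_i-\psi)^+,\]
extended by zero outside $B_1$. The maximum of two subsolutions is a subsolution, so $L_i\bar g_i\geq-1$ in $\R^n$. By \eqref{eq:mean-value}, Proposition~\ref{prop:walk} applies to $\bar g_1,\bar g_2$ for every $\rho\leq1$. Notice that $g_i=N\bar g_i$ in $B_{3/4}$.

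Set $\tau:=1/(K+1)$ and $\delta:=\frac12\tau^{n+4}$. Let $0<r\leq1/4$, $\rho:=2r$, and $x\in B_{1/2}$. For $z\in B_{\tau r}(x)$ we have $z+\tau rE_i\subset B_r(x)$. The mean value inequality and Jensen's inequality then give
\begin{equation}\label{eq:sup-mean}
\omega_1(x,\tau r)\leq\tau^{-n}\fint_{B_r(x)}g_1,\qquad \omega_2(x,\tau r)^2\leq\tau^{-n}\fint_{B_r(x)}g_2^2.
\end{equation}

Suppose first that $|\{g_1>0\}\cap B_r(x)|\leq\delta|B_r|$. Then \eqref{eq:sup-mean} gives $\omega_1(x,\tau r)\leq\frac12\tau^4\omega_1(x,r)$, and therefore
\[(\omega_1\omega_2^2)(x,\tau r)\leq\tfrac12\tau^4(\omega_1\omega_2^2)(x,r).\]

Suppose now that $|\{g_1>0\}\cap B_r(x)|>\delta|B_r|$. For $y\in B_r(x)$, the ellipsoid $y+\rho E_i$ contains $B_r(x)$ and has volume at most $(2K)^n|B_r|$. Hence
\[P_1\bar g_1(y)\geq c\,\omega_1(x,\tau r),\qquad P_2\one_{\{\bar g_2=0\}}(y)\geq(2K)^{-n}\delta.\]
Together with the second inequality in \eqref{eq:sup-mean}, this shows that
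\[(\omega_1\omega_2^2)(x,\tau r)\leq C\fint_{B_r(x)}(P_1\bar g_1)\;\bar g_2^2\;P_2\one_{\{\bar g_2=0\}}\,dy.\]

Let $\Phi(r)$ be the left-hand side of \eqref{eq:two-phase}. Integrating over $x\in B_{1/2}$ and using Proposition~\ref{prop:walk}, we obtain
\[\Phi(\tau r)\leq\tfrac12\tau^4\Phi(r)+Cr^4\qquad\text{for }0<r\leq1/4.\]
Since $\Phi\leq|B_{1/2}|$, Lemma~\ref{lem:iteration} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix a nonnegative $\eta\in C_c^\infty(B_1)$, with integral one and positive in $\overline{B_{1/2}}$. For any test function $\varphi$, we write $\varphi_r:=r^{-n}\varphi(\cdot/r)$. To a pair of nonnegative functions $g_1,g_2$ we associate
\begin{equation}\label{eq:def-m}
m(x,r):=\min\bigl\{g_1*\eta_r(x),\ g_2*\eta_r(x)\bigr\}.
\end{equation}

Except in Section~\ref{subsec:constant}, $u\in C^2(B_1)$ is a fixed solution of \eqref{eq:bellman}--\eqref{eq:operators}, and
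\[g_1:=f_2-L_2u,\qquad g_2:=f_1-L_1u.\]
The equation says precisely that $g_1,g_2\geq0$ and $g_1g_2=0$. The errors due to the variable coefficients will be measured by
\[e(x,r):=rH(x,r)+r^2,\qquad\text{where}\quad H(x,r):=\osc_{B_r(x)}D^2u.\]
All estimates take place in a ball $B_a$ with $a<1$, and for $r$ sufficiently small. Unless they are called universal, constants may depend on $u$, the data, $a$, and the exponents, but not on $x$ or $r$.

\subsection{A fourth-order criterion}

We first reduce the theorem to a decay estimate for $m$ and $e$. We use three standard facts on Besov spaces, for $1<p<\infty$.

\begin{enumerate}
\item[(B1)] Let $T$ be a compactly supported distribution and let $t<0$. If $\|T*\varphi_r\|_{L^p}=O(r^t)$ as $r\downarrow0$ for every $\varphi\in C_c^\infty(B_1)$, then $T\in B^t_{p,\infty}$. This is contained in the characterization by local means \cite[Section~1.4]{Triebel2006}.
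\item[(B2)] If $\mathcal L$ is an elliptic differential operator of order $k$ with smooth coefficients, and $\mathcal Lv\in B^t_{p,\infty,\loc}$, then $v\in B^{t+k}_{p,\infty,\loc}$. This follows from the $L^p$ Sobolev bounds for a parametrix \cite[Chapter~13]{Taylor2011} and real interpolation.
\item[(B3)] If $0<s<t$, then $B^t_{p,\infty}\subset W^{s,p}$.
\end{enumerate}

\begin{lem}\label{lem:criterion}
Let $1<p<\infty$ and $0<\kappa<2$. Suppose that, for every $a<1$,
\[\|m(\cdot,r)\|_{L^p(B_a)}+\|e(\cdot,r)\|_{L^p(B_a)}=O(r^\kappa)\qquad\text{as }r\downarrow0.\]
Then $u\in W^{s,p}_{\loc}(B_1)$ for every $s<2+\kappa$.
\end{lem}

\begin{proof}
In the sense of distributions, we have the two expressions
\begin{equation}\label{eq:two-expressions}
L_1L_2u=L_1f_2-L_1g_1=L_2f_1-L_2g_2+[L_1,L_2]u.
\end{equation}
Fix $\zeta,\varphi\in C_c^\infty(B_1)$. The test function $\Theta(y):=\zeta(y)\varphi_r(x-y)$ is supported in $B_r(x)$, and satisfies $|D^j\Theta|\leq Cr^{-n-j}$ for $j\leq3$. Since $g_i\geq0$,
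\begin{equation}\label{eq:test}
|\langle L_ig_i,\Theta\rangle|\leq Cr^{-n-2}\int_{B_r(x)}g_i\leq Cr^{-2}\,g_i*\eta_{2r}(x).
\end{equation}

The commutator $[L_1,L_2]$ has smooth coefficients and order at most three. Let $\Pi$ be the second-order Taylor polynomial of $u$ at $x$, so that $|u-\Pi|\leq r^2H(x,r)$ in $B_r(x)$. Writing $u=\Pi+(u-\Pi)$, we find
\[|\langle[L_1,L_2]u,\Theta\rangle|\leq C+Cr^{-1}H(x,r)=Cr^{-2}e(x,r).\]
The terms $L_1f_2$ and $L_2f_1$ contribute at most $C\leq Cr^{-2}e(x,r)$.

At each point $x$, we now use the better of the two expressions in \eqref{eq:two-expressions}. This gives
\[\bigl|(\zeta L_1L_2u)*\varphi_r(x)\bigr|=|\langle L_1L_2u,\Theta\rangle|\leq Cr^{-2}\bigl(m(x,2r)+e(x,r)\bigr).\]
For small $r$, the left-hand side vanishes outside a fixed ball $B_a$. By (B1), $L_1L_2u\in B^{\kappa-2}_{p,\infty,\loc}$. Since $L_1L_2$ is elliptic of order four, we conclude by (B2) and (B3).
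\end{proof}

\subsection{The constant-coefficient estimate}\label{subsec:constant}

In this subsection $L_i=\tr(A_iD^2)$ has constant coefficients. Given $\alpha\in(0,1)$, define
\begin{equation}\label{eq:gamma}
\gamma(p):=
\begin{cases}
\displaystyle 1+\frac1p,&1\leq p\leq3,\\[3mm]
\displaystyle\frac4p+\alpha\Bigl(1-\frac3p\Bigr),&3\leq p<\infty.
\end{cases}
\end{equation}
It is important that the same quantity $m$ appears on both sides of the next estimate, since this is what allows us to iterate it.

\begin{prop}\label{prop:constant}
Let $R:=14K^3$. There are universal constants $\alpha\in(0,1)$ and $C$ such that the following holds. Let $g_1,g_2\in C(B_{2R})$ be nonnegative, with
\[g_1g_2=0,\qquad L_1g_1=L_2g_2\quad\text{distributionally in }B_{2R}.\]
Then, for all $1\leq p<\infty$ and $0<\theta\leq1/(4K)$,
\[\|m(\cdot,\theta)\|_{L^p(B_{1/2})}\leq C\theta^{\gamma(p)}\,m(0,R).\]
\end{prop}

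\begin{proof}
All constants in this proof are universal. In the open set $\{g_1>0\}$ we have $g_2=0$, and so $L_1g_1=0$ there. As $g_1$ is continuous and nonnegative, it satisfies the mean value inequality on small ellipsoids around every point. Hence
\[\mu:=L_1g_1=L_2g_2\]
is a nonnegative measure. Let $N:=\max_i\sup_{B_1}g_i$.

\smallskip

\emph{Step 1.} We claim that
\begin{equation}\label{eq:three-bounds}
\begin{gathered}
\int_{B_{1/2}}m(\cdot,\theta)\leq C\theta^2N,\qquad \int_{B_{1/2}}m(\cdot,\theta)^3\leq C\theta^4N^3,\\
\sup_{B_{1/2}}m(\cdot,\theta)\leq C\theta^\alpha N.
\end{gathered}
\end{equation}

For the first bound, take $\rho=\theta$ in the definition of $P_i$, so that $g_i*\eta_\theta\leq CP_ig_i$. At each point one of the $g_i$ vanishes, and both functions $P_ig_i-g_i$ are nonnegative. Thus
\[m(\cdot,\theta)\leq C(P_1g_1-g_1)+C(P_2g_2-g_2).\]
Let $\zeta\in C_c^\infty(B_{3/4})$ be nonnegative, with $\zeta=1$ in $B_{1/2}$. Since $E_i$ is symmetric, $|P_i\zeta-\zeta|\leq C\theta^2\one_{B_1}$. Therefore
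\[\int_{B_{1/2}}(P_ig_i-g_i)\leq\int\zeta\,(P_ig_i-g_i)=\int g_i\,(P_i\zeta-\zeta)\leq C\theta^2N.\]

The second bound follows from Theorem~\ref{thm:two-phase}, because $m^3\leq\omega_1\omega_2^2$.

For the third bound, let $x\in B_{1/2}$ and $(2K+1)r\leq1/2$. One of the two functions, say $g_i$, vanishes on at least half of $B_r(x)$. For $z\in B_r(x)$, the ellipsoid $z+2rE_i$ contains $B_r(x)$, is contained in $B_{(2K+1)r}(x)$, and has volume at most $(2K)^n|B_r|$. The mean value inequality for $g_i$ then gives
\[(\omega_1\omega_2)(x,r)\leq\bigl(1-\tfrac12(2K)^{-n}\bigr)\,(\omega_1\omega_2)\bigl(x,(2K+1)r\bigr).\]
Iterating, $m(x,\theta)^2\leq(\omega_1\omega_2)(x,\theta)\leq C\theta^{2\alpha}N^2$ for a universal $\alpha\in(0,1)$.

This proves \eqref{eq:three-bounds}. We interpolate by H\"older's inequality, between the first two bounds if $p\leq3$ and between the last two if $p\geq3$, to get
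\[\|m(\cdot,\theta)\|_{L^p(B_{1/2})}\leq C\theta^{\gamma(p)}N.\]

\smallskip

\emph{Step 2.} If $m(\cdot,\theta)$ vanishes in $B_{1/2}$, there is nothing to prove. Otherwise $g_1-g_2$ changes sign in $B_{3/4}$, so there is $x_0\in B_{3/4}$ with $g_1(x_0)=g_2(x_0)=0$. We show that in this case $N\leq Cm(0,R)$.

Since $g_i(x_0)=0$, Jensen's formula for subharmonic functions reads
\[\fint_{\partial B_t}g_i(x_0+A_i^{1/2}y)\,dS(y)=\frac{1}{|\partial B_1|\sqrt{\det A_i}}\int_0^t\frac{\mu(x_0+\varrho E_i)}{\varrho^{n-1}}\,d\varrho.\]
Let $J(t):=\int_0^t\varrho^{1-n}\mu(B_\varrho(x_0))\,d\varrho$. Averaging the formula over the radii, and using $B_1\subset E_i\subset B_K$, we obtain
\[cJ(t/2)\leq\fint_{x_0+tE_i}g_i\leq CJ(Kt),\qquad i=1,2,\]
whenever $B_{Kt}(x_0)\subset B_{R/2}$. Take $t=K+2$, so that $z+E_i\subset x_0+tE_i$ for all $z\in B_1$. For any $i,j\in\{1,2\}$,
\[\sup_{B_1}g_i\leq C\fint_{x_0+tE_i}g_i\leq CJ(Kt)\leq C\fint_{x_0+2KtE_j}g_j\leq C\,g_j*\eta_R(0).\]
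In the last two inequalities we used $B_{2K^2t}(x_0)\subset B_{R/2}$. Hence $N\leq Cm(0,R)$, as we wanted.
\end{proof}

Before turning to variable coefficients, we record the consequence for the broken-conductivity equation.

\begin{cor}\label{cor:broken}
Let $A_1,A_2$ be constant positive definite symmetric matrices, and let $q\in C(B_1)$ be a distributional solution of
\[\diver\bigl(A_1\nabla q^+-A_2\nabla q^-\bigr)=0\qquad\text{in }B_1.\]
Then $q\in W^{1,4}_{\loc}(B_1)$, and
\[\int_{B_{1/2}}|\nabla q(x+h)-\nabla q(x)|^3\,dx=O(|h|)\qquad\text{as }h\to0.\]
\end{cor}

\begin{proof}
Take $g_1=q^+$ and $g_2=q^-$. By Proposition~\ref{prop:constant}, scaling, and a finite covering, $\|m(\cdot,r)\|_{L^p(B_a)}=O(r^{\gamma(p)})$ for every $a<1$. By \eqref{eq:test} and (B1), the distribution $L_1q^+=L_2q^-$ belongs to $B^{\gamma(p)-2}_{p,\infty,\loc}$ for $1<p<\infty$. Thus $q^\pm\in B^{\gamma(p)}_{p,\infty,\loc}$, by (B2). The two claims follow from $\gamma(4)>1$ and $\gamma(3)=4/3$.
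\end{proof}

\subsection{Freezing the coefficients}

We return to the solution $u$ of \eqref{eq:bellman}. The next lemma shows that, below the exponent $\gamma(p)$, the decay of $m$ follows from that of the error $e$.

\begin{lem}\label{lem:freezing}
Let $1<p<\infty$ and $0<\kappa<\gamma(p)$. If $\|e(\cdot,r)\|_{L^p(B_a)}=O(r^\kappa)$ for every $a<1$, then also $\|m(\cdot,r)\|_{L^p(B_a)}=O(r^\kappa)$ for every $a<1$.
\end{lem}

\begin{proof}
Fix $a<1$. Let $r$ be small and $x_0\in B_{a+Rr}$, and write
\[B:=B_{2Rr}(x_0),\qquad e_0:=e(x_0,2Rr),\qquad L_i^0:=\tr\bigl(A_i(x_0)D^2\bigr).\]

\emph{Step 1: The frozen problem.}
Set $h_i:=f_i-(L_i-L_i^0)u$, so that $L_iu-f_i=L_i^0u-h_i$. Let $\Pi$ be the second-order Taylor polynomial of $u$ at $x_0$. Since $|A_i-A_i(x_0)|\leq Cr$ in $B$,
\[|(L_i-L_i^0)(u-\Pi)|\leq CrH(x_0,2Rr)\qquad\text{in }B.\]
The function $f_i-(L_i-L_i^0)\Pi$ is bounded in $C^2(B)$, uniformly in $x_0$ and $r$. It therefore differs from an affine function $\ell_i$ by at most $Cr^2$. Hence
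\begin{equation}\label{eq:affine}
|h_i-\ell_i|\leq Ce_0\qquad\text{in }B.
\end{equation}

Let $v\in C^2(B)\cap C(\overline B)$ be the solution of
\[\max\{L_1^0v-\ell_1,\,L_2^0v-\ell_2\}=0\quad\text{in }B,\qquad v=u\quad\text{on }\partial B;\]
see \cite[Theorem~17.18]{GilbargTrudinger2001}. By \eqref{eq:affine}, $u$ solves this equation up to an error of at most $Ce_0$. Comparing $v$ with the functions $u\pm Ce_0\bigl((2Rr)^2-|x-x_0|^2\bigr)$, we get
\begin{equation}\label{eq:comparison}
|u-v|\leq Cr^2e_0\qquad\text{in }B.
\end{equation}

The functions $\tilde g_1:=\ell_2-L_2^0v$ and $\tilde g_2:=\ell_1-L_1^0v$ are continuous and nonnegative, and their product vanishes. Since the $\ell_i$ are affine and the $L_i^0$ commute,
\[L_1^0\tilde g_1=L_2^0\tilde g_2\qquad\text{distributionally in }B.\]
Thus Proposition~\ref{prop:constant} applies to the functions $\tilde g_i(x_0+r\,\cdot)$.

\smallskip

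\emph{Step 2: One scale.}
Let $\tilde m$ be given by \eqref{eq:def-m} for the pair $\tilde g_1,\tilde g_2$. We have
\[g_1-\tilde g_1=(h_2-\ell_2)-L_2^0(u-v),\]
and similarly for $g_2-\tilde g_2$. Convolve with $\eta_t$ and move the derivatives onto the kernel. By \eqref{eq:affine} and \eqref{eq:comparison},
\[|m(x,t)-\tilde m(x,t)|\leq C\bigl(1+r^2/t^2\bigr)e_0\qquad\text{whenever }B_t(x)\subset B.\]
We use this for $t=\theta r$ and for $t=Rr$, where $0<\theta\leq1/(4K)$. Together with Proposition~\ref{prop:constant}, it gives
\begin{equation}\label{eq:one-scale}
\Bigl(\fint_{B_{r/2}(x_0)}m(x,\theta r)^p\,dx\Bigr)^{1/p}\leq C\theta^{\gamma(p)}m(x_0,Rr)+C\theta^{-2}e(x_0,2Rr),
\end{equation}
with $C$ independent of $\theta$.

\smallskip

\emph{Step 3: Iteration.}
Let $\Phi(t):=\|m(\cdot,t)\|_{L^p(B_{a+t})}$, which is bounded for small $t$. We take the $L^p$ norm of \eqref{eq:one-scale} with respect to $x_0\in B_{a+Rr}$. If $x\in B_{a+\theta r}$, then $B_{r/2}(x)\subset B_{a+Rr}$. By Fubini's theorem, the norm of the left-hand side is therefore at least $\Phi(\theta r)$. Hence
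\[\Phi(\theta r)\leq C\theta^{\gamma(p)}\Phi(Rr)+C\theta^{-2}r^\kappa.\]
Since $\kappa<\gamma(p)$, we can fix $\theta$ so small that $C\theta^{\gamma(p)}\leq\frac12(\theta/R)^\kappa$. Lemma~\ref{lem:iteration}, with $\tau=\theta/R$, gives $\Phi(r)=O(r^\kappa)$.
\end{proof}

\subsection{Proof of the main result}

It remains to estimate $e$. We use the Evans--Krylov estimate with variable coefficients, in the following form. There is a universal $\alpha\in(0,1)$ such that
\begin{equation}\label{eq:evans-krylov}
H(x,\theta r)\leq C\theta^\alpha\bigl(H(x,r)+r\bigr)\qquad\text{whenever }B_r(x)\subset B_a,\ 0<\theta\leq1,
\end{equation}
with $C$ independent of $\theta$. To see this, let $\Pi$ be the second-order Taylor polynomial of $u$ at $x$, and set
\[\bar u(y):=\frac{(u-\Pi)(x+ry)}{r^2\,(H(x,r)+r)}.\]
Then $|\bar u|\leq1$ in $B_1$. Treating the lower-order terms as given Lipschitz functions, we see that $\bar u$ solves a convex, uniformly elliptic equation $F(D^2\bar u,y)=0$, where
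\[F(0,0)=0,\qquad |F(M,y)-F(M,y')|\leq C|y-y'|\,(|M|+1).\]
The interior estimate \cite[Theorems~6.6 and~8.1]{CaffarelliCabre1995} gives $[D^2\bar u]_{C^\alpha(B_{1/2})}\leq C$, which implies \eqref{eq:evans-krylov}. Decreasing $\alpha$ if necessary, we assume that the same exponent appears in \eqref{eq:gamma}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove that
\begin{equation}\label{eq:full-range}
u\in W^{s,p}_{\loc}(B_1)\qquad\text{for all }1<p<\infty\text{ and }s<2+\gamma(p).
\end{equation}
By Lemmas~\ref{lem:criterion} and~\ref{lem:freezing}, it suffices to show that $\|e(\cdot,r)\|_{L^p(B_a)}=O(r^{\gamma(p)})$ for every $a<1$.

\smallskip

\emph{Step 1: The case $p\geq4$.}
By \eqref{eq:evans-krylov}, $e(x,r)\leq Cr^{1+\alpha}$ in $B_a$. Since $\gamma(p)<1+\alpha$ for $p\geq4$, \eqref{eq:full-range} holds in this range. Moreover, $\gamma(p)>1$ when $p<4+\frac{\alpha}{1-\alpha}$. In particular,
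\begin{equation}\label{eq:w34}
u\in W^{3,4+\alpha}_{\loc}(B_1).
\end{equation}

\smallskip

\emph{Step 2: The case $1<p<4$.}
We feed \eqref{eq:w34} back into the error term. Let $B_{2r}(x)\subset B_a$ and $0<\theta\leq1$. For $y\in B_r(x)$, \eqref{eq:evans-krylov} gives
\[|D^2u(y)-D^2u*\eta_{\theta r}(y)|\leq H(y,\theta r)\leq C\theta^\alpha\bigl(H(x,2r)+r\bigr),\]
while
\[|D(D^2u*\eta_{\theta r})(y)|\leq C\theta^{-n}\fint_{B_{2r}(x)}|D^3u|.\]
Fixing $\theta$ small, we deduce that
\begin{equation}\label{eq:oscillation}
H(x,r)\leq\frac14H(x,2r)+Cr\Bigl(1+\fint_{B_{2r}(x)}|D^3u|\Bigr).
\end{equation}
Take the $L^4$ norm in $x$ over a smaller ball. By \eqref{eq:w34}, the last term has norm $O(r)$. Lemma~\ref{lem:iteration}, with $\tau=1/2$ and $\kappa=1$, then shows that $H(\cdot,r)$ has norm $O(r)$. Since $a<1$ is arbitrary,
\[\|e(\cdot,r)\|_{L^4(B_a)}=O(r^2)\qquad\text{for every }a<1.\]
As $\gamma(p)<2$, this proves \eqref{eq:full-range} for $1<p<4$.

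Now let $(s,p)$ satisfy \eqref{eq:range}. If $1<p\leq3$, then $s<3+\frac1p=2+\gamma(p)$. If $p>3$, then $s\leq2+\frac4p<2+\gamma(p)$. In both cases \eqref{eq:full-range} applies. If $p=1$, then $s<4$, and we use \eqref{eq:full-range} with slightly larger values of $s$ and $p$. Together with \eqref{eq:w34}, this proves the first part of the theorem.

\smallskip

\emph{Step 3: Optimality.}
Suppose first that $s\geq3+\frac1p$. In any dimension $n\geq2$, let
\[L_1=\Delta,\qquad L_2=\Delta+\partial_{11},\qquad u=-\tfrac12x_1x_2^2+\tfrac1{12}(x_1^+)^3-\tfrac16(x_1^-)^3.\]
Then $L_1u=-\frac12x_1^+$ and $L_2u=-x_1^-$, so $\max\{L_1u,L_2u\}=0$. The derivative $\partial_{111}u$ equals $1$ for $x_1<0$ and $\frac12$ for $x_1>0$. Such a step function is not in $W^{1/p,p}_{\loc}$, and hence $u\notin W^{s,p}_{\loc}(B_1)$.

Suppose now that $2+\frac4p<s<3+\frac1p$ and $n\geq4$. Choose $\sigma\in(0,1)$ with $2+\sigma+\frac4p<s$, and let $u_\sigma$ be as in \eqref{eq:example}. Take a unit vector $z\in\R^4$ with $u_\sigma(z)\neq0$, and let $\delta_h^4$ denote the fourth forward difference with increment $h$. The fourth derivative of $t^{2+\sigma}$ is negative for $t>0$, so $\delta_z^4u_\sigma(z)\neq0$. By homogeneity,
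\[\|\delta_{rz}^4u_\sigma\|_{L^p(B_{2r})}=c\,r^{2+\sigma+4/p}\qquad\text{with }c>0.\]
On the other hand, as $s<4$, the fourth differences of a function in $W^{s,p}_{\loc}$ are $O(r^s)$ in $L^p_{\loc}$. Thus $u_\sigma\notin W^{s,p}_{\loc}(B_1)$. The same argument applies after adding $n-4$ dummy variables.
\end{proof}

We finish with the bound on the singular set.

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
Fix $a<1$ and $t\in(0,1/3)$, and let
\[d:=n-3+3\beta-3t.\]
By Theorem~\ref{thm:main}, $D^3u\in W^{t,3}(B_a)$. That is, the function
\[G(y):=\int_{B_a}\frac{|D^3u(y)-D^3u(z)|^3}{|y-z|^{n+3t}}\,dz\]
is integrable in $B_a$. Consequently,
\[\int_{B_r(x)}G=O(r^d)\qquad\text{as }r\downarrow0\]
holds at every $x\in B_a$ if $d\leq0$, and at $\mathcal H^d$-almost every $x\in B_a$ if $d>0$; see \cite[Section~2.4.3]{EvansGariepy1992}. At such a point,
\[\fint_{B_r(x)}\fint_{B_r(x)}|D^3u(y)-D^3u(z)|^3\,dy\,dz\leq Cr^{3t-n}\int_{B_r(x)}G=O\bigl(r^{3(\beta-1)}\bigr).\]
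The averages of $|D^3u|$ over $B_r(x)$ and $B_{r/2}(x)$ therefore differ by $O(r^{\beta-1})$. Since $\beta<1$, summing over dyadic radii gives
\[\fint_{B_r(x)}|D^3u|=O(r^{\beta-1}).\]
By \eqref{eq:oscillation} and Lemma~\ref{lem:iteration}, with $\tau=1/2$ and $\kappa=\beta$, we get $H(x,r)=O(r^\beta)$. Hence $x\notin\Sigma_\beta(u)$. Letting $t\uparrow1/3$ and $a\uparrow1$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AltCaffarelliFriedman1984}
H.~W. Alt, L.~A. Caffarelli, and A.~Friedman,
\emph{Variational problems with two phases and their free boundaries},
Trans. Amer. Math. Soc. \textbf{282} (1984), 431--461.

\bibitem{AnderssonMikayelyan2013}
J.~Andersson and H.~Mikayelyan,
\emph{The zero level set for a certain weak solution, with applications to the Bellman equations},
Trans. Amer. Math. Soc. \textbf{365} (2013), 2297--2316.

\bibitem{BrezisEvans1979}
H.~Br\'ezis and L.~C. Evans,
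\emph{A variational inequality approach to the Bellman--Dirichlet equation for two elliptic operators},
Arch. Rational Mech. Anal. \textbf{71} (1979), 1--13.

\bibitem{CaffarelliCabre1995}
L.~A. Caffarelli and X.~Cabr\'e,
\emph{Fully Nonlinear Elliptic Equations},
Amer. Math. Soc. Colloq. Publ., vol.~43, American Mathematical Society, 1995.

\bibitem{CaffarelliDeSilvaSavin2018}
L.~Caffarelli, D.~De~Silva, and O.~Savin,
\emph{Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D},
Arch. Ration. Mech. Anal. \textbf{228} (2018), 477--493.

\bibitem{Evans1982}
L.~C. Evans,
\emph{Classical solutions of fully nonlinear, convex, second-order elliptic equations},
Comm. Pure Appl. Math. \textbf{35} (1982), 333--363.

\bibitem{EvansGariepy1992}
L.~C. Evans and R.~F. Gariepy,
\emph{Measure Theory and Fine Properties of Functions},
CRC Press, 1992.

\bibitem{FernandezReal2026}
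X.~Fern\'andez-Real,
\emph{Bellman equations with sub-Lipschitz Hessians},
preprint (2026), arXiv:2607.11618.

\bibitem{GilbargTrudinger2001}
D.~Gilbarg and N.~S. Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order},
Classics in Mathematics, Springer, 2001.

\bibitem{Krylov1982}
N.~V. Krylov,
\emph{Boundedly inhomogeneous elliptic and parabolic equations},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 487--523.

\bibitem{Lawler1989}
G.~F. Lawler,
\emph{Intersections of random walks with random sets},
Israel J. Math. \textbf{65} (1989), 113--132.

\bibitem{Lawler1991}
G.~F. Lawler,
\emph{Intersections of Random Walks},
Probability and its Applications, Birkh\"auser, 1991.

\bibitem{SoaveTerracini2023}
N.~Soave and S.~Terracini,
\emph{An anisotropic monotonicity formula, with applications to some segregation problems},
J. Eur. Math. Soc. \textbf{25} (2023), 3727--3765.

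\bibitem{Taylor2011}
M.~E. Taylor,
\emph{Partial Differential Equations III: Nonlinear Equations},
2nd ed., Appl. Math. Sci., vol.~117, Springer, 2011.

\bibitem{Triebel2006}
H.~Triebel,
\emph{Theory of Function Spaces III},
Monogr. Math., vol.~100, Birkh\"auser, 2006.

\end{thebibliography}

\end{document}
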